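\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}

\title[Sheeting for Allen--Cahn in every dimension]{Sheeting and its singular set for stable solutions to the Allen--Cahn equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable solutions to the Allen--Cahn equation in dimension $n+1$ whose energy converges to a hyperplane with multiplicity $Q$. For every $n$, we prove that along a subsequence the level sets converge in $C^{2,\theta}$ as $Q$ disjoint graphs, outside a closed set of locally finite $(n-10)$-dimensional Minkowski content. This set is empty for $n\le9$ and discrete for $n=10$, and the bound is optimal for each $n\ge10$. As a consequence, we obtain the partial regularity predicted by Wang and Wei. We also show that in large dimensions the zero sets need not be graphs across the singular set.
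\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns stable solutions of the Allen--Cahn equation near a hyperplane of higher multiplicity. Our aims are to extend the sheeting theorem of Liu--Luo--Wang--Wei--Wei--Wu \cite{L} to all dimensions and to find the exact size of the set where sheeting can fail.

Let $W\ge0$ be a smooth function on $\R$ whose only critical points are $-1,0,1$, with
\begin{equation}\label{wells}
 W(\pm1)=0,\qquad W''(\pm1)=k_\pm^2,\quad k_\pm>0,\qquad W''(0)<0.
\end{equation}
No symmetry is assumed. Let $g$ be the increasing solution of $g''=W'(g)$ with $g(0)=0$ and $g(\pm\infty)=\pm1$, and put $\sigma_0=\int g'^2$. We write $X=(x,z)\in\R^n\times\R$ and $\omega_n=|B_1^n|$. A solution of
\begin{equation}\label{ac}
 \varepsilon^2\Delta u=W'(u),\qquad |u|\le1,
\end{equation}
is stable if $\int\varepsilon^2|D\varphi|^2+W''(u)\varphi^2\ge0$ for all $\varphi\in C_c^1$. We study stable solutions $u_j$ in $B_1^{n+1}$, with parameters $\varepsilon_j\to0$, such that
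\begin{equation}\label{planar}
 \varepsilon_j|Du_j|^2\,dX\rightharpoonup Q\sigma_0\mathcal H^n\lfloor\{z=0\}
 \quad\text{locally in }B_1^{n+1},\qquad Q\in\mathbb N.
\end{equation}

For stable minimal hypersurfaces, the theorems of Schoen--Simon \cite{SS} and Wickramasekera \cite{Wic} turn weak closeness to a hyperplane into a decomposition into smooth graphs, in any dimension. Through the work of Hutchinson--Tonegawa \cite{HT} and Tonegawa--Wickramasekera \cite{TW}, they apply to limits of stable solutions of \eqref{ac}. They do not describe the solutions before the limit, whose layers attract each other.

Wang--Wei \cite{WW} proved uniform $C^{2,\theta}$ estimates for $n\le9$ when the layers are already known to be graphs; see also Chodosh--Mantoulidis \cite{CM} for $n=2$. Theorem~1.1 of \cite{L} derives the graphs from \eqref{planar} alone, again for $n\le9$, and \cite[Proposition~5.2]{L} treats $Q=1$ for all $n$. The recent progress in other directions concerns entire solutions. It includes the classification of stable solutions in $\R^7$ for the quartic potential \cite{OAI}, energy growth under finite Morse index \cite{LZ}, and the possible multiplicities of planar blowdowns in high dimensions, found by Gui--Jin--Liu--Wang--Wei--Zhao \cite{G}. To our knowledge, no local sheeting theorem was available for $n\ge10$ and $Q\ge2$.

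Our first result covers all dimensions and multiplicities.

\begin{theorem}\label{main}
Let $n\ge1$, and let $u_j$ be stable solutions of \eqref{ac} in $B_1^{n+1}$ satisfying \eqref{planar}. After passing to a subsequence, there is a relatively closed set $\Sigma\subset B_1^n$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $\rho<1$ there is $C=C(n,W,Q,\rho)$ such that
\[
 \mathcal L^n\bigl(\{x\mid\dist(x,\Sigma\cap B_\rho^n)<s\}\bigr)\le Cs^{10}\qquad\text{for }0<s<1.
\]
\item Let $B\Subset B_1^n\setminus\Sigma$ be a ball, let $B\times(-h,h)\Subset B_1^{n+1}$, and let $b<1$. For large $j$ and all $|t|\le b$, the set $\{u_j=t\}\cap(B\times(-h,h))$ consists of exactly $Q$ disjoint smooth graphs over $B$. They tend to zero in $C^{2,\theta}(B)$ for every $\theta<1$, uniformly in $t$.
\end{enumerate}
\end{theorem}

By (i), $\Sigma$ is empty for $n\le9$. No subsequence is then needed, and we recover \cite[Theorem~1.1]{L}. For $n=10$ the set $\Sigma$ is locally finite, and for $n>10$ it has locally finite $\mathcal H^{n-10}$ measure.

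\begin{remark}
The exponent in (i) is optimal for every $W$ and every $n\ge10$. By \cite[Theorem~1.2(i)]{G}, there is a stable solution of $\Delta U=W'(U)$ in $\R^{11}$ whose blowdown is $\{z=0\}$ with multiplicity two; solutions of this type go back to Agudelo--del Pino--Wei \cite{ADW}. Set $u_j(x,z)=U((x_1,\dots,x_{10},z)/\varepsilon_j)$. If (ii) held near a point with $x_1=\dots=x_{10}=0$, all level sets of $U$ would be horizontal. Then $U$ would be a single heteroclinic, which has multiplicity one. Hence $\Sigma$ contains an $(n-10)$-dimensional disk.
\end{remark}

Wang--Wei \cite[Remark~1.4]{WW} predicted that, for graphical layers in ambient dimension $N=n+1\ge11$, their estimate should survive outside a closed set of dimension at most $N-10$. We obtain this with the optimal bound $N-11$ and without the graphical hypothesis.

\begin{corollary}\label{curved}
Let $u_j$ be stable solutions of \eqref{ac} in an open subset of $\R^{n+1}$, with $\varepsilon_j\to0$ and locally bounded energy. Suppose that their varifolds converge, and let $M$ be the regular part of the limiting support. Fix $\theta<1$. Along a subsequence, there is a relatively closed set $\Sigma\subset M$, empty if $n\le9$ and of Hausdorff dimension at most $n-10$ otherwise, such that near each point of $M\setminus\Sigma$ the zero sets are disjoint unions of graphs with uniformly bounded $C^{2,\theta}$ norms.
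\end{corollary}

In the examples of \cite{ADW,G} the zero set still consists of graphs, and only the estimates degenerate. One may therefore ask whether the zero sets are graphs in every dimension with no exceptional set, as for minimal hypersurfaces. Our second result gives a negative answer.

\begin{theorem}\label{neck}
For every $W$ as above there is $n_0$ with the following property. For $n\ge n_0$, there is a stable solution $U\colon\R^{n+1}\to[-1,1]$ of $\Delta U=W'(U)$ such that $U(\cdot/\varepsilon)$ satisfies \eqref{planar} with $Q=2$ as $\varepsilon\to0$, and
\[
 U(0,z)<0\qquad\text{for all }z\in\R.
\]
\end{theorem}

We do not determine the least possible $n_0$, which is at least $10$. For curved limits, we prove only the dimension bound of Corollary~\ref{curved}, and not finiteness of the measure.

The proof of Theorem~\ref{main} starts from the estimates in \cite[Sections~2--3]{L}, which hold in every dimension. Where \cite{L} excludes microscopic necks by classifying entire solutions, we allow them and show that their capacity is negligible. Exact identities for $g^{-1}(u)$ then give, for each gap and at each scale, limiting inequalities
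\[
 \Delta\psi\ge-\alpha,\qquad \int\alpha\zeta^2\le\int|D\zeta|^2,\qquad \alpha\asymp e^\psi.
\]
The gaps have logarithmic width, so even a small tilt distorts their interaction by an unbounded factor. We therefore measure them along the normals of an approximating minimal graph. The resulting curvature term has a favorable sign, as in \cite{WW}. For the stable Liouville equation, the estimates of Crandall--Rabinowitz \cite{CR} and Farina \cite{Far} give $e^\psi\in L^p$ for $p<5$, and Wang \cite{W12} deduced the dimension bound $n-10$; see \cite{FF} for other nonlinearities. We adapt these arguments, and use a truncation at the critical exponent to reach weak $L^5$.

Theorem~\ref{neck} rests on the fact that, for large $n$, the axially symmetric equation is close to the parabolic Allen--Cahn equation on the line, with time $-|x|^2/2n$. Under that flow two layers annihilate.

The paper is arranged as follows. Section~\ref{s2} constructs Lipschitz layers, and Section~\ref{s3} derives the limiting inequalities. Theorem~\ref{main} and Corollary~\ref{curved} are proved in Section~\ref{s4}, and Theorem~\ref{neck} in Section~\ref{s5}.

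\section{Flatness and Lipschitz layers}\label{s2}

In this section we approximate the zero set, across all necks, by $Q$ Lipschitz graphs. We assume $n\ge2$, since the case $n=1$ follows by adding a variable.

Put $R=1/\varepsilon_j$ and $u=u_j(\varepsilon_j\,\cdot)$, so that $\Delta u=W'(u)$ in $B_R$. We usually omit the index $j$ and take it large. Fix $\rho_0<1$ and constants $0<c_0\ll h_0\ll1-\rho_0$. Base points lie in $B^n_{\rho_0R}$, and vertical lines are truncated at $|z|=h_0R$. We write $\T_r(x)=B_r^n(x)\times(-h_0R,h_0R)$ and $\E(A)=\int_A|Du|^2/2+W(u)$. A \emph{scale sequence} is a subsequence of indices with a choice of centers and of radii $r\to\infty$, $r\le c_0R$. Since $\rho_0$ is arbitrary and $c_0$ may be decreased, earlier results apply on slightly larger bases and on fixed multiples of $r$.

\subsection{Identities and known estimates}
Since $-1<u<1$, we can define
\[
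 w=g^{-1}(u),\qquad S=g'(w),\qquad T=SD^2w,\qquad
 \xi=W(u)-\tfrac12|Du|^2=\tfrac12S^2(1-|Dw|^2).
\]
Let $\kappa=-g''/g'$, evaluated at $w$ when no argument is shown. Then $\kappa(\pm\infty)=\pm k_\pm$ and $|\kappa'|\le Cg'$, and $g'(t)$ is comparable to $e^{-k_\pm|t|}$ for $\pm t\ge0$. The equation reads $\Delta w=-\kappa(1-|Dw|^2)$. Direct differentiation gives, for every constant vector $e$,
\begin{gather}
 \Delta\xi+2\kappa Dw\cdot D\xi=(\tr T)^2-|T|^2,\qquad \tr T=-2\kappa\xi/S,\label{xieq}\\
 \Div(S^2Dw_e)=-2\kappa'\xi w_e,\label{weq}\\
 \Div\nu=\partial_\nu\xi/|Du|^2\qquad\text{for }\nu=\pm Du/|Du|.\label{Heq}
\end{gather}
Also $\Delta S-W''(u)S=2\kappa'\xi/S$. Stability with the test function $S\zeta$ of Villegas (see \cite[Section~2.2]{L}) therefore becomes
\begin{equation}\label{stab}
 \int2\kappa'\xi\zeta^2\le\int S^2|D\zeta|^2 .
\end{equation}

We use the following facts, valid for all $n\ge2$. Their constants depend only on $n,W,Q,\rho_0$, and on $k'$ in (K5).
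\begin{enumerate}[label=(K\arabic*)]
\item The sets $\{|u|\le b\}$, $b<1$, have height $o(R)$, and $\int|D_xu|^2=o(R^n)$ on interior regions. We have $\E(B_r)\le Cr^n$, and $\E(B_r)\ge cr^n$ if $r\ge1$ and the center is a zero. If $\int_{B_r}|D_xu|^2=o(r^n)$ along a scale sequence, then a subsequence of the rescaled energies converges locally in the ball to a locally finite union of horizontal hyperplanes with integer multiplicities, and the zeros approach these hyperplanes. See \cite[Theorem~1]{HT} and \cite[Lemma~2.1, (2.2), and the proof of Proposition~3.11]{L}.
\item $|Dw|+|D^2w|\le C$ and $|Du|\le S+e^{-cR}$ \cite[(2.4) and Lemma~2.4]{L}.
\item $\int_{B_r}(S|\xi|+|T|^2)\le Cr^{n-2}$ for large $r$ \cite[Proposition~2.6, (2.6), (2.18)]{L}.
\item The function $\mathcal K=|DD_xu|^2-|D|D_xu||^2$ satisfies $\int_{B_r}\mathcal K\le Cr^{-2}\int_{B_{2r}}|D_xu|^2$. If $P$ are zeros with $\int_{B_1(P)}\mathcal K\to0$, then a subsequence of $u(P+\cdot)$ converges locally smoothly to $g(e\cdot X)$ for a unit vector $e$ \cite[(2.5) and Lemma~2.2]{L}.
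\item For each $k'<k_\pm$, we have $S\le Ce^{-k'\dist(\cdot,\{u=0\})}$ on $\{\pm u>0\}$.
\end{enumerate}
For (K5), a stable entire solution of one sign is a well \cite[Lemma~4.5]{L}. Hence $|u|$ is close to $1$ far from the zeros, and we compare $1-|u|$ with radial solutions of $\Delta v=k''^2v$, where $k'<k''<k_\pm$.

\subsection{Flatness above the transition thickness}
We first show that the vertical direction remains an approximate normal at every scale. This is the part of the iteration in \cite[Section~5.1]{L} that does not depend on the dimension.

\begin{lemma}\label{flat}
Along every scale sequence, $\int_{B_r}|D_xu|^2=o(r^n)$.
\end{lemma}

\begin{proof}
By (K5), we may assume that the centers are zeros. For a radius $\rho$ and a unit vector $e$, let $E(\rho,e)$ be $\rho^{-n}\int(|Du|^2-|e\cdot Du|^2)$ over the cylinder with axis $e$ and with radius and half-height $64\rho$. We need two results of \cite{L} for sequences with $\rho\to\infty$ and $E=E(\rho,e)\to0$.

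First, Proposition~3.12 there, with $\gamma=3/4$, gives
\begin{equation}\label{morrey}
 r^{-n}\int_{B_r}(|Du|^2-|e\cdot Du|^2)\le CE(\rho/r)^{1/2}+Cr^{-2}
 \qquad\text{if }C\max\{E^2\rho,1\}\le r\le\rho.
\end{equation}
Second, suppose that $E>1/\rho$, that the limit at scale $\rho$ in the half-size cylinder is the central hyperplane with multiplicity $Q$, and that all limits at smaller scales have density ratios at most $Q$. Proposition~3.19 there provides fixed constants $\tau\in(0,1)$ and $C_0$ such that, along a subsequence, either the central hyperplane in the limit at scale $\sqrt E\rho$ has multiplicity less than $Q$, or there are unit vectors $e^+$ with
\begin{equation}\label{step}
 |e^+-e|\le C_0\sqrt E,\qquad E(\tau\rho,e^+)\le E/8.
\end{equation}

We argue by induction on $Q$. Start from $(c_0R,e_{n+1})$, and replace $(\rho,e)$ by $(\tau\rho,e^+)$ as long as $\tau\rho\ge r$ and \eqref{step} can be satisfied. Summing \eqref{step}, we see that the final pair has $E\to0$ and $e\to e_{n+1}$. It thus suffices to show that the left side of \eqref{morrey} tends to zero. This is clear if $E^2\rho/r\to0$, so assume $r\le CE^2\rho$. Then $E>1/\rho$ and $r=o(\sqrt E\rho)$, and the iteration stopped because \eqref{step} was impossible.

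By \eqref{planar} and monotonicity, all limits have density ratios at most $Q$. Hence the limit at scale $\rho$ either has central multiplicity less than $Q$ or satisfies the hypotheses of the second result. In both cases, at one of the scales $\rho$ and $\sqrt E\rho$, the solutions converge in a small ball to a single hyperplane of multiplicity less than $Q$. This cannot happen for $Q=1$. For $Q>1$, the induction hypothesis in that ball completes the proof.
\end{proof}

A zero $P$ is \emph{$L$-good} if $\|w(P+\cdot)\mp z\|_{C^3(B_L)}\le1/L$ for one choice of sign, and \emph{$L$-bad} otherwise.

\begin{lemma}\label{bad}
For fixed $L$ and along every scale sequence, the $L$-bad zeros in $B_r$ can be covered by $o(r^{n-2})$ unit balls.
\end{lemma}

\begin{proof}
If $u(P+\cdot)\to g(e\cdot X)$, then Lemma~\ref{flat}, with radii increasing slowly, shows that $e$ is vertical. By (K4), therefore, $\int_{B_1(P)}\mathcal K\ge c(L)>0$ at all $L$-bad zeros for large $j$. On the other hand, $\int_{B_{2r}}\mathcal K=o(r^{n-2})$ by (K4) and Lemma~\ref{flat}.
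\end{proof}

\subsection{Construction of the layers}
We now carry the multiplicity from the largest scale down to single vertical lines.

\begin{proposition}\label{layers}
There are a constant $C_*$, depending on the sequence, and $\frac14$-Lipschitz functions $f_1\le\dots\le f_Q$ with the following properties for large $j$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the vertical line over $x$ has distance at least $C_*$ from the $C_*$-bad zeros, then its zeros are exactly $f_1(x)<\dots<f_Q(x)$.
\item Every zero lies within distance $C_*$ of one of the graphs.
\item Lemma~\ref{bad} holds with $\T_r(x)$ in place of $B_r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $L_1$ so that the zero set has slope at most $1/4$ at $L_1$-good zeros. Consider a cylinder $B^n_{4s}(x)\times(z_1,z_2)$ with no zeros within distance $s$ of its top and bottom. Set $\mu(t)=\E(B_t^n(x)\times(z_1,z_2))/(\sigma_0\omega_nt^n)$. We claim that there is $s_0$ such that, if $j$ is large, $s\ge s_0$ and $\mu(4s)\le Q+1$, then
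\begin{equation}\label{integer}
 |\mu(t)-q|<\tfrac14\quad\text{for }s\le t\le2s
\end{equation}
for some integer $q$. Moreover, if all zeros in the cylinder are $L_1$-good, its axis contains exactly $q$ zeros.

It suffices to check this along a scale sequence. By the lower bound in (K1), the zeros over $B_{3s}^n(x)$ lie in boundedly many balls of radius $s$. By Lemma~\ref{flat} and (K1), they lie within $o(s)$ of finitely many horizontal hyperplanes. Using (K5), we see that $\mu(t)$ tends to the total multiplicity $q$ of these hyperplanes. If all zeros are $L_1$-good, they form graphs of slope at most $1/4$, whose number $q'$ is bounded by the energy. By (K5), each vertical segment over $B^n_{2s}(x)$ has bounded energy. By Lemma~\ref{bad}, this energy is $q'\sigma_0+o(1)$ outside a base set of measure $o(s^n)$. Thus $q'=q$, and the claim follows.

If $q\le Q$, we may apply the claim again with $s/2,s/4,\dots$, and $q$ does not change. Starting from $s=c_0R$ and full tubes, we find that \eqref{integer} holds with $q=Q$ for all tubes of radius at least $s_0$. This proves (c). It also shows that each line at distance at least $8s_0$ from the $L_1$-bad zeros has exactly $Q$ zeros $f_1<\dots<f_Q$.

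Suppose that two such lines satisfy $|f_i(x)-f_i(x')|>|x-x'|/4$, with $r=|x-x'|\to\infty$. Then $r=o(R)$, and the zeros in $\T_{3r}(x)$ lie within $o(r)$ of finitely many horizontal hyperplanes. Choose $z_2$ between $f_i(x)$ and $f_i(x')$, at distance at least $cr$ from these hyperplanes. Apply the iteration below $z_2$ to both lines, starting from $s=cr/2$. On each line, the number of zeros below $z_2$ equals the total multiplicity of the hyperplanes below $z_2$. This contradicts the choice of $z_2$.

Hence the Lipschitz bound holds whenever $|x-x'|\ge s_1$, for some fixed $s_1$. For lines at distance at least $s_1+8s_0$ from the $L_1$-bad zeros, it holds at shorter distances by the choice of $L_1$. We extend the $f_i$ from these lines by McShane's formula, which preserves their order. This gives (a).

Finally, suppose that a zero $P$ has distance $r\to\infty$ from the graphs. All zeros in $B_{r/2}(P)$ then lie on the remaining lines. These lines lie in $o(r^{n-2})$ tubes of fixed radius, each of bounded energy. So these zeros are covered by $o(r^{n-2})$ unit balls, and (K5) gives $\E(B_{r/4}(P))=o(r^n)$. This contradicts (K1) and proves (b).
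\end{proof}

By (b), (K5), and the Lipschitz bound,
\begin{equation}\label{decay}
 S(x,z)\le C\exp\bigl(-\tfrac78k_\pm\min_i|z-f_i(x)|\bigr)\qquad\text{on }\{\pm u\ge0\}.
\end{equation}
For $0\le i\le Q$, let $\Omega_i=\{f_i<z<f_{i+1}\}$, where $f_0=-h_0R$ and $f_{Q+1}=h_0R$. On the lines in (a), $u$ has a fixed sign $s_i$ in $\Omega_i$, and these signs alternate. Passing to a subsequence, we assume that they do not depend on $j$. We write $k_i=\sqrt{W''(s_i)}$. Boundary terms on $|z|=h_0R$ are $O(e^{-cR})$ and will be omitted.

\section{The limiting inequalities for the gaps}\label{s3}

The aim of this section is to identify the interaction of adjacent layers at an arbitrary scale, without knowing that the layers are regular.

Fix a smooth function $G$, equal to $0$ on $(-\infty,-\frac34]$ and to $1$ on $[\frac34,\infty)$, such that $G'$ is even and $0\le G'\le1$. We define
\[
 a=\sigma_0^{-1}G'(w_z)S^2|Dw_z|^2,\qquad \Theta(x,r)=r^{2-n}\int_{\T_r(x)}a.
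\]
The density $a$ vanishes near good zeros, and detects the change of sign of $w_z$ inside a gap. Let $\mathcal A$ be the gradient of a smooth uniformly convex function with bounded Hessian, such that $\mathcal A(p)=p/\sqrt{1+|p|^2}$ for $|p|\le1/2$. Let $m_i=m_i^{x,r}$ solve
\[
 \Div\mathcal A(Dm_i)=0\ \text{ in }B_r^n(x),\qquad m_i=f_i\ \text{ on }\partial B_r^n(x).
\]

Fix a scale sequence with centers $x$. We write base points as $x+ry$ and set
\[
 \langle F\rangle(y)=r^2\int F(x+ry,z)\,dz,\qquad \alpha_i=\langle a\mathbf 1_{\Omega_i}\rangle.
\]
Thus $\Theta(x,r)=\sum_i\int_{B_1}\alpha_i\,dy$. We call $\psi,\alpha\in L^1_{\rm loc}(B_1^n)$ a \emph{Liouville pair} with constant $\Lambda$ if
\begin{equation}\label{pair}
 \Delta\psi\ge-\alpha,\qquad \Lambda^{-1}e^\psi\le\alpha\le\Lambda e^\psi,\qquad
 \int\alpha\zeta^2\le\int|D\zeta|^2\quad\text{for }\zeta\in C_c^1(B_1).
\end{equation}

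\begin{proposition}\label{limit}
Every scale sequence has a subsequence with the following properties, where $\Lambda$ and $C$ depend only on $n,W,Q,\rho_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each $\alpha_i$ converges weakly as a measure in $B_1$. The limit is either zero or the function $\alpha$ of a Liouville pair with constant $\Lambda$.
\item $\fint_{B_r^n(x)}|f_i-m_i|\le C\Theta(x,r)+o(1)$ for $1\le i\le Q$.
\item $k_i(m_{i+1}-m_i)(x)\ge(2-o(1))\log r$ for $1\le i<Q$.
\end{enumerate}
\end{proposition}

\subsection{Integral bounds and removal of the bad zeros}
We first improve the weight in (K3), so that the regions near the wells become negligible. We also control traces on the layers; related pointwise estimates appear in \cite{LZ}.

\begin{lemma}\label{bounds}
For every fixed $L$,
\[
 \int_{B_2}\bigl\langle S^{1/2}|\xi|+|T|^2\bigr\rangle\,dy\le C,\qquad
 \int_{B_1}r^2\sup_{\{z:\,|w|\le L\}}\bigl(|D^2w|^2+|\xi|+|D\xi|\bigr)\,dy\le C_L.
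\]
\end{lemma}

\begin{proof}
By \eqref{decay}, (K3) holds on $\T_{4r}(x)$. Let $h$ be smooth, zero for $t\le L_0$, and equal to $e^{-k_+t/2}$ for $t\ge L_0+1$. For large fixed $L_0$, we have $(h'-2\kappa h)'\ge k_+^2h$ on $[L_0+1,\infty)$. By the formula for $\tr T$, we also have $|\xi|\le CS|T|$ on $\{w\ge L_0\}$. Moreover,
\[
 \Delta(h(w))-\Div(2\kappa h(w)Dw)=(h'-2\kappa h)'+O(|\xi|/S^2).
\]
Multiply \eqref{xieq} by $h(w)$ and a horizontal cutoff at scale $r$, and integrate by parts. This gives
\[
 \int_{\T_{2r}\cap\{w>L_0+1\}}h(w)|\xi|\le C\int_{\T_{4r}}\bigl(S|\xi|+|T|^2+r^{-1}S|T|\bigr)+o(1)\le Cr^{n-2},
\]
because the negative part of $\xi$ is exponentially small by (K2). The other well is treated in the same way.

On a unit ball centered in $\{|w|\le L\}$, all derivatives of $w$ are bounded and $S$ is bounded below. By \eqref{xieq} and the derivative of \eqref{weq}, the pair $(D^2w,\xi)$ solves there a homogeneous linear system with principal part $\Delta$ and bounded coefficients. Hence $|D^2w|^2\le C_L\int(|T|^2+S|\xi|)$ on the half ball, with the integral taken over the unit ball. Equation~\eqref{xieq} then gives the same bound for $|\xi|+|D\xi|$ at the center. Integration in $y$ proves the second estimate.
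\end{proof}

By Proposition~\ref{layers}(c), we can let $L_j\to\infty$ so slowly that the lines in $\T_{2r}(x)$ within distance $2L_j$ of an $L_j$-bad zero lie over $o(r^{n-2})$ unit balls. Let $Z$ be the corresponding set of $y$. Choose a cutoff $0\le\chi(y)\le1$, equal to one outside $Z$ and to zero on the lines within distance $L_j$ of such a zero, with $|D\chi|\le r$. Then
\begin{equation}\label{chi}
 r^2|Z|+r\|D\chi\|_{L^1}+\|D\chi\|_{L^2}\to0,\qquad \int_Z\alpha_i\to0.
\end{equation}
The last assertion holds because $\alpha_i\le Cr^2$ by (K2) and \eqref{decay}. Over $\{\chi>0\}$, we have $w=s_i(z-f_i)+o(1)$ in $C^2$ at bounded distance from the $i$th graph. By \eqref{decay}, $|w|$ is large far from the graphs.

A \emph{test sequence} is a sequence of Lipschitz functions $\zeta$, supported in a fixed compact subset of $B_1$, vanishing where $\chi=0$, and bounded in $H^1\cap L^\infty$. We write $F_1\approx F_2$ if $\int(F_1-F_2)\zeta\,dy\to0$ for every test sequence.

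\subsection{The layer equations and stability}
On $\{\chi>0\}$, put
\[
 H_i=r^2\Div_x\mathcal A(Df_i),\qquad \xi_i(y,t)=r^2\xi(x+ry,f_i+t),\qquad
 \Phi_i(t)=\frac1{\sigma_0}\int_{-\infty}^tg'(s_i\tau)^2\,d\tau.
\]
By \eqref{Heq} and Lemma~\ref{bounds}, $H_i$ and $\xi_i(\cdot,0)$ are bounded in $L^1$. So are the functions
\[
 b_i^\pm=\xi_i(\cdot,0)-H_i\int_0^{\pm\infty}g'(s_it)^2\,dt,\qquad\text{which satisfy}\quad\sigma_0H_i=b_i^--b_i^+.
\]
The next lemma shows that they are the values of $r^2\xi$ on the two sides of the layer.

\begin{lemma}\label{affine}
Uniformly for bounded $t$, we have $\partial_t\xi_i\approx-\sigma_0\Phi_i'H_i$ and $\xi_i\approx(1-\Phi_i)b_i^-+\Phi_ib_i^+$.
\end{lemma}

\begin{proof}
Fix $L$, and let $\beta(y)$ be the supremum of $|Dw_z|$ over $|z-f_i|\le L$. Differentiating $|Dw|^2=1-2\xi/S^2$ gives $|Dw_z|\le C_L(|\xi|+|D\xi|+|D_xw||D^2w|)$ there. Since $\xi$, $D\xi$ and $D_xw$ tend uniformly to zero on this region, Lemma~\ref{bounds} yields $\int_{\{\chi>0\}}r^2\beta^2\to0$.

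Let $\nu=(\nu',\nu_z)$ be the upward normal of the level sets. At height $f_i+t$,
\[
 \Div\nu-\Div_x[\nu'(\cdot,f_i+t)]=\partial_z\nu\cdot(-Df_i,1)=O(\beta^2),
\]
because $\partial_z\nu\perp\nu$ and $(-Df_i,1)$ is parallel to $\nu(\cdot,f_i)$. Furthermore, $r[\nu'(\cdot,f_i+t)-\nu'(\cdot,f_i)]\to0$ in $L^2$, and $\nu'(\cdot,f_i)=-\mathcal A(Df_i)$. One integration by parts therefore gives $r^2\Div\nu\approx-H_i$. By \eqref{Heq},
\[
 \xi_z=g'(s_it)^2\Div\nu+o(1)|D\xi|.
\]
Lemma~\ref{bounds} now gives the first relation, and the second follows by integration in $t$.
\end{proof}

We next express $b_i^\pm$ through $\alpha_i$. The point is that the same function then occurs, with matching constants, in the equation and in the stability inequality. Let $S_i(y)$ be the value of $S$ at height $(f_i+f_{i+1})/2$.

\begin{lemma}\label{toda}
We have $\alpha_0\approx\alpha_Q\approx0$ and
\begin{equation}\label{layereq}
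 H_i\approx\frac{\alpha_{i-1}}{2k_{i-1}}-\frac{\alpha_i}{2k_i}\qquad\text{for }1\le i\le Q.
\end{equation}
For $1\le i<Q$ and every test sequence,
\begin{align}
 \int\alpha_i\zeta^2&\le\int|D\zeta|^2+o(1),\label{gapstab}\\
 \int\alpha_i\zeta&\le C\int r^2S_i^2|\zeta|+o(1).\label{mid}
\end{align}
\end{lemma}

\begin{proof}
In $\Omega_i$ put $v=|w|$. Then $v_z$ is close to $1$ near the lower layer and to $-1$ near the upper layer. Let $\gamma$ increase from $0$ to $1$ on $[L,L+1]$, and let $F$ be either $1$ or $G$. We test \eqref{weq} for $v_z$ with $\zeta\gamma(v)F(v_z)\mathbf 1_{\Omega_i}$ and multiply by $r^{2-n}$.

By Lemma~\ref{bounds} and $|\kappa'|\le CS$, the right side contributes $O(e^{-cL})$. So does the term with $D\zeta$, by Cauchy--Schwarz and the bound $\int_{\{v>L\}}S^2\,dz\le Ce^{-cL}$. In the term with $\gamma'$ we use the identity
\[
 S^2Dv\cdot Dv_z=-S^2\partial_z(\xi/S^2)=-\xi_z-2\kappa w_z\xi
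\]
and Lemma~\ref{affine}. Up to $o(1)+O(e^{-cL})$, this term is the integral of $\zeta$ against $-2k_iF(1)b_i^++2k_iF(-1)b_{i+1}^-$. Here we set $b_0^+=b_{Q+1}^-=0$. Finally, $\gamma(v)=1$ wherever $F'(v_z)\ne0$. Letting $j\to\infty$ and then $L\to\infty$, we obtain
\[
 \bigl\langle F'(v_z)S^2|Dv_z|^2\mathbf 1_{\Omega_i}\bigr\rangle\approx2k_i\bigl(F(1)b_i^+-F(-1)b_{i+1}^-\bigr).
\]
The two choices of $F$ give
\begin{equation}\label{flux}
 \sigma_0\alpha_i\approx2k_ib_i^+\approx2k_ib_{i+1}^-\qquad\text{for }0\le i\le Q.
\end{equation}
This proves the first assertion and \eqref{layereq}. For \eqref{mid}, take $F=1$ and insert a further cutoff that passes from $1$ to $0$ within unit distance of the middle of the gap. The contribution of the upper layer is then replaced by a term bounded by $C\int r^2S_i^2|\zeta|$, by (K2).

To prove \eqref{gapstab}, define $\Psi=1-G(|w|_z)$ in $\Omega_{i-1}$, $\Psi=1$ in $\Omega_i$, $\Psi=G(|w|_z)$ in $\Omega_{i+1}$, and $\Psi=0$ elsewhere. Over $\{\chi>0\}$, this function equals one near the layers $i$ and $i+1$ and vanishes near the others. We use $\zeta\Psi$ in \eqref{stab}. Since $G'^2\le G'$,
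\[
 \int S^2\Psi^2\,dz=2\sigma_0+o(1),\qquad \langle S^2|D\Psi|^2\rangle\le\sigma_0(\alpha_{i-1}+\alpha_{i+1}).
\]
The cross term tends to zero by Cauchy--Schwarz, because $|w|\to\infty$ on the support of $D\Psi$.

For the left side of \eqref{stab}, integration by parts and $\int\kappa g'^2=-\int g'g''=0$ give
\[
 \int\kappa'(s_lt)\Phi_l(t)\,dt=k_l,\qquad\int\kappa'(s_lt)(1-\Phi_l(t))\,dt=k_{l-1}.
\]
The region $|w|>L$ again contributes $O(e^{-cL})$. Hence Lemma~\ref{affine} and \eqref{flux} yield
\[
 \langle2\kappa'\xi\Psi^2\rangle\approx\sum_{l=i}^{i+1}(2k_{l-1}b_l^-+2k_lb_l^+)\approx\sigma_0(\alpha_{i-1}+2\alpha_i+\alpha_{i+1}).
\]
The terms $\alpha_{i\pm1}$ cancel from the two sides of \eqref{stab}, and \eqref{gapstab} follows.
\end{proof}

\subsection{Comparison with minimal graphs}
It remains to relate $\alpha_i$ to the width of the gap and to exclude concentration.

\begin{proof}[Proof of Proposition~\ref{limit}]
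We pass to subsequences freely, and denote by $\bar\alpha_i$ the weak limit of $\alpha_i$. By \eqref{chi}, we may use $\chi\zeta$ as a test sequence for any $\zeta\in C_c^1(B_1)$. Thus $\bar\alpha_0=\bar\alpha_Q=0$, and each $\bar\alpha_i$ satisfies the last inequality in \eqref{pair}.

\emph{Step 1. The distance from the minimal graphs.}
Since $\fint|Df_i|^2\to0$, the same holds for $m_i$. By interior estimates, $M_i(y)=(m_i(x+ry)-m_i(x))/r$ tends to zero in $C^\infty_{\rm loc}(B_1)$. In particular, its graph is minimal over compact subsets. Put $\varphi_i(y)=(f_i-m_i)(x+ry)\in H_0^1(B_1)$. For $\zeta\in H_0^1\cap L^\infty$, splitting $\zeta=\chi\zeta+(1-\chi)\zeta$ gives
\[
 \int\mathsf AD\varphi_i\cdot D\zeta=-\int\chi H_i\zeta-r\int\zeta\mathcal A(Df_i)\cdot D\chi+r\int(1-\chi)\mathcal A(Df_i)\cdot D\zeta.
\]
Here $\mathsf A$ is uniformly elliptic and tends to the identity in measure. By \eqref{chi}, the data are the sum of a bounded sequence in $L^1$ and a null sequence in $H^{-1}$. Testing with truncations, we get
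\begin{equation}\label{trunc}
 \int_{\{|\varphi_i|<\lambda\}}|D\varphi_i|^2\le C\lambda\qquad\text{for }\lambda\ge1.
\end{equation}
By Stampacchia's estimate \cite{St}, $\varphi_i$ is bounded in $W_0^{1,p}$ for $p<n/(n-1)$. Hence $\varphi_i\to\bar\varphi_i$ in $L^1(B_1)$, and \eqref{layereq} gives
\begin{equation}\label{phieq}
 \Delta\bar\varphi_i=\frac{\bar\alpha_{i-1}}{2k_{i-1}}-\frac{\bar\alpha_i}{2k_i},\qquad\bar\varphi_i\in W_0^{1,1}(B_1).
\end{equation}
The $L^1$ estimate for this Dirichlet problem proves (b).

Let $\ell=(\log r)^2$, and work on a compact subset of $B_1$. Call $y$ \emph{regular} if $B^n_{2\ell}(x+ry)$ does not meet $x+rZ$ and the mean of every $|D(f_l-m_l)|^2$ over this ball is at most $r^{-1/2}$. Since $|\varphi_l|\le Cr$, \eqref{trunc} gives $\fint_{B_r^n(x)}|D(f_l-m_l)|^2\le C/r$. The other points $y$ therefore have measure $O(r^{-1/2})$. For regular $y$, Poincar\'e's inequality and the Lipschitz bound show that $f_l-m_l$ has oscillation $o(1)$ on $B_\ell^n(x+ry)$.

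\emph{Step 2. The normal width.}
Fix $1\le i<Q$. The function $h(y)=(m_{i+1}-m_i)(x+ry)$ is nonnegative by comparison, and solves a linear uniformly elliptic equation. If $h(0)/\log r\to\infty$, then the same holds locally uniformly by Harnack's inequality. In that case (c) holds, and we set $\bar\psi=-\infty$. Otherwise we may assume $h=O(\log r)$ in $C^3_{\rm loc}$. We then define
\[
 d=\frac{f_{i+1}-f_i}{\sqrt{1+|DM_i|^2}},\qquad d_0=\frac h{\sqrt{1+|DM_i|^2}},\qquad
 \psi=2\log r-k_id,\qquad\psi_0=2\log r-k_id_0.
\]
Since $M_{i+1}-M_i=h/r$ up to a constant, the function $h$ solves the linearized minimal surface equation at $M_i$ with error $O(\ell/r)$. Equivalently, on the graph $\Gamma$ of $M_i$ we have $\Delta_\Gamma d_0+|A_\Gamma|^2d_0=O(\ell/r)$. As $d_0\ge0$, it follows that
\begin{equation}\label{sub}
 \Delta_\Gamma\psi_0\ge-o(1).
\end{equation}

Let $y$ be regular, with $d(y)=O(\log r)$. Over $B_\ell^n(x+ry)$, the two layers lie within $o(1)$ of two parallel hyperplanes at distance $d=d(y)$. Let $t_1,t_2$ be the signed distances to these hyperplanes, positive between them. We claim that
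\begin{equation}\label{twosided}
 \alpha_i(y)\ge ce^{\psi(y)},\qquad r^2S_i(y)^2\le Ce^{\psi(y)}.
\end{equation}
By (K2), we have $|Dw|\le1+e^{-cR}$ within distance $O(\log r)$ of the zeros. Hence $|w|\le\min\{t_1,t_2\}+1$ on the segment of $\Omega_i$ over $y$. Along this segment $G(|w|_z)$ passes from $1$ to $0$, so
\[
 1\le\int G'(w_z)S^2w_{zz}^2\,dz\int S^{-2}\,dz\le Cr^{-2}\alpha_i(y)e^{k_id}.
\]
For the second inequality, let $q=1-|u|$ in the gap over $B^n_{\ell/2}(x+ry)$. By (K5),
\[
 \Delta q-k_i^2q\ge-Cq^2\ge-C(e^{-3k_it_1/2}+e^{-3k_it_2/2}).
\]
With horizontal coordinates $x'$ centered at $x+ry$, the maximum principle gives
\[
 q\le\sum_{l=1}^2\bigl(C_1e^{-k_it_l}-C_2e^{-3k_it_l/2}\bigr)+e^{-c\ell}\sum_{l=1}^n\cosh(k_ix'_l)
\]
for suitable $C_1\gg C_2\gg1$ and small $c$. At the midpoint this proves \eqref{twosided}. Its constants do not depend on the sequence.

If $k_id>3\log r$, then $e^\psi<1/r$. Thus $e^\psi\le C\alpha_i+1/r$ at all regular points, while $\psi\le2\log r$ everywhere. It follows that the positive part of $\psi$ is bounded in $L^1_{\rm loc}$. The same is true of $\psi_0$, because $|\psi-\psi_0|\le k_i(|\varphi_i|+|\varphi_{i+1}|)$. By \eqref{sub}, $\psi_0$ is locally bounded above, which proves (c).

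The metric of $\Gamma$ converges smoothly to the Euclidean one. By \eqref{sub} and the weak Harnack inequality, either $\psi_0\to-\infty$ locally uniformly, or $\psi_0$ converges in $L^1_{\rm loc}$ to a subharmonic function $\bar\psi_0$. In the first case set $\bar\psi=-\infty$. In the second, $\psi\to\bar\psi=\bar\psi_0-k_i(\bar\varphi_{i+1}-\bar\varphi_i)$ almost everywhere. Then \eqref{phieq} gives $\Delta\bar\psi\ge-\bar\alpha_i$, and Fatou's lemma gives $e^{\bar\psi}\le C\bar\alpha_i$.

\emph{Step 3. Absence of concentration.}
We show that $\bar\alpha_i\le Ce^{\bar\psi}$ in all cases. Fix $\zeta\in C_c^1(B_1)$ and $\lambda\ge1$, and put $\beta=\min\{1,(|\varphi_i|+|\varphi_{i+1}|)/\lambda\}$. By \eqref{gapstab}, \eqref{chi} and \eqref{trunc},
\[
 \int\alpha_i\zeta^2\beta^2\le C_\zeta/\lambda+o(1).
\]
We apply \eqref{mid} to $\chi\zeta^2(1-\beta^2)$. If $h/\log r\to\infty$, then $r^2S_i^2\to0$ uniformly where this function is nonzero, by \eqref{decay}. Otherwise $d=O(\log r)$ and $\psi\le C_{\zeta,\lambda}$ there. At regular points we use \eqref{twosided} and dominated convergence. At the other points, \eqref{decay} gives $r^2S_i^2\le C_{\zeta,\lambda}r^{1/4}$, and their measure is $O(r^{-1/2})$. Hence
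\[
 \int\zeta^2\,d\bar\alpha_i\le C\int\zeta^2e^{\bar\psi}+C_\zeta/\lambda.
\]
Letting $\lambda\to\infty$ completes the proof of (a).
\end{proof}

\section{The singular set and local sheeting}\label{s4}

We define $\Sigma$ from the limit at the largest scale and bound its size by an endpoint estimate. Outside $\Sigma$, we apply Proposition~\ref{limit} at all smaller scales to separate the layers, and then prove second-order estimates.

\subsection{An endpoint estimate for Liouville pairs}
The second part of the next lemma follows the small-energy argument of Wang \cite{W12}.

\begin{lemma}\label{liou}
There are $C>0$ and $\eta,\tau\in(0,1/4)$, depending only on $n$ and $\Lambda$, such that every Liouville pair has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\int_{B_{1/2}\cap\{\alpha>\lambda\}}\alpha\le C\lambda^{-4}$ for all $\lambda>0$.
\item If $\int_{B_1}\alpha\le\eta$, then $\tau^{2-n}\int_{B_\tau}\alpha\le\frac12\int_{B_1}\alpha$.
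\end{enumerate}
\end{lemma}

\begin{proof}
On a slightly smaller ball, mollification preserves the first and last inequalities in \eqref{pair}. By Jensen's inequality, it also preserves $e^\psi\le\Lambda\alpha$. We estimate $e^\psi$ using only these three inequalities, so by Fatou's lemma we may assume that the pair is smooth.

Let $F$ be locally Lipschitz, with $0\le F(t)\le e^{qt}$ for some $q>0$, and let $\zeta$ be a smooth cutoff. Then $\int D\psi\cdot D(F(\psi)^2\zeta^2)\le\int\alpha F(\psi)^2\zeta^2\le\int|D(F(\psi)\zeta)|^2$. Expanding and integrating the cross terms by parts, we find
\begin{equation}\label{farina}
 \int(2FF'-F'^2)|D\psi|^2\zeta^2
 \le\int F^2|D\zeta|^2+\int\Bigl(\int_{-\infty}^\psi F^2-\frac{F^2}2\Bigr)\Delta\zeta^2
 \le C\int_{\operatorname{supp}\zeta}e^{2q\psi}.
\end{equation}
For $F=e^{qt}$ with $q<2$, this and stability give $\int e^{(2q+1)\psi}\zeta^2\le C\int_{\operatorname{supp}\zeta}e^{2q\psi}$. Stability also bounds $e^\psi$ in $L^1_{\rm loc}$. Taking $q=\frac12,1,\frac32$, we obtain
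\begin{equation}\label{L4}
 \int_{B_{1/2}}e^{2\psi}\le C\int_{B_1}\alpha,\qquad\int_{B_{3/4}}e^{4\psi}\le C.
\end{equation}
Now take $q=2$ and $F(t)=\min\{e^{2t},e^{M+t},e^{2M+1}\}$. The function $2FF'-F'^2$ is at least $e^{4M}$ on $(M,M+1)$ and vanishes elsewhere. For $\zeta$ supported in $B_{3/4}$, \eqref{farina} and \eqref{L4} give
\[
 \int_{\{M<\psi<M+1\}}|D\psi|^2\zeta^2+|\{\psi>M\}\cap B_{3/4}|\le Ce^{-4M}.
\]
Stability with $\zeta\min\{(\psi-M)_+,1\}$ yields $\int_{\{\psi>M+1\}}e^\psi\zeta^2\le Ce^{-4M}$. Returning to the original pair and using $\alpha\le\Lambda e^\psi$, we obtain (a).

For (b), let $\epsilon=\int_{B_1}\alpha$, and let $P\ge0$ solve $-\Delta P=\alpha$ in $B_{1/2}$ with zero boundary values. Then $e^{\psi-P}$ is subharmonic and at most $\Lambda\alpha$. Hence $\alpha\le C\epsilon$ on $B_{1/4}\cap\{P\le1\}$. Since $\|P\|_{L^{1+1/n}}\le C\epsilon$, we have $|\{P>1\}|\le C\epsilon^{1+1/n}$. By \eqref{L4} and Cauchy--Schwarz,
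\[
 \tau^{2-n}\int_{B_\tau}\alpha\le C\tau^2\epsilon+C\tau^{2-n}\epsilon^{1+1/(2n)}.
\]
We choose first $\tau$ and then $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(i)}]
The images of the measures $R^{2-n}a\,dX$ under $(x,z)\mapsto x/R$ are locally bounded. By (K5), the choice of $h_0$ does not affect their limits. We fix a subsequence along which they converge locally in $B_1^n$. By Proposition~\ref{limit} with $r=sR$, the limit has a density $\alpha$, and $s^2\alpha(x+s\,\cdot)$ is a sum of at most $Q-1$ functions from Liouville pairs whenever $x\in B_{\rho_0}^n$ and $s\le c_0$. Lemma~\ref{liou}(a) and a finite covering give
\begin{equation}\label{weak5}
 \int_{B_{\rho_0}\cap\{\alpha>\lambda\}}\alpha\le C\lambda^{-4}.
\end{equation}

Let $\Sigma$ be the set of $x$ at which $s^{2-n}\int_{B_s(x)}\alpha$ does not tend to zero as $s\to0$. If this quantity is less than $\eta$ for one $s\le c_0$, the same is true at nearby points. By Lemma~\ref{liou}(b), none of these points belongs to $\Sigma$. Thus $\Sigma$ is relatively closed, and $\int_{B_s(x)}\alpha\ge\eta s^{n-2}$ for $x\in\Sigma\cap B_{\rho_0}$ and $s\le c_0$. At least $\eta s^{n-2}/2$ of this integral comes from $\{\alpha>\eta/(2\omega_ns^2)\}$. For $\rho<\rho_0$ and small $s$, \eqref{weak5} therefore allows at most $Cs^{10-n}$ disjoint balls of radius $s$ centered in $\Sigma\cap B_\rho$. This proves (i).
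\end{proof}

\subsection{Separation of the layers}
We follow the heights $m_i^{x,r}(x)$ from $r\sim R$ down to $r\sim1$.

\begin{lemma}\label{sep}
Each point of $B_1^n\setminus\Sigma$ is the center of a ball $V$ such that
\begin{equation}\label{gap}
 k_i(f_{i+1}-f_i)\ge(2-o(1))\log R\quad\text{uniformly on }RV,\qquad 1\le i<Q.
\end{equation}
Moreover, for every $L$, all zeros over $RV$ are $L$-good when $j$ is large.
\end{lemma}

\begin{proof}
There are $V$ and $s>0$ such that $\Theta(x,sR)\le\eta$ for $x\in RV$ and large $j$. Fix $\delta\in(0,\eta/2)$. By Proposition~\ref{limit}, Lemma~\ref{liou}(b), and a contradiction argument, there is $r_\delta$ such that for large $j$ and $r_\delta\le r\le sR$,
\begin{gather*}
 \Theta(x,r)\le\eta\ \Longrightarrow\ \Theta(x,\tau r)\le\tfrac12\Theta(x,r)+\delta,\\
 \fint_{B_r^n(x)}|f_i-m_i^{x,r}|\le C\Theta(x,r)+\delta,\qquad
 k_i(m_{i+1}^{x,r}-m_i^{x,r})(x)\ge(2-\delta)\log r.
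\end{gather*}
For $r_l=\tau^lsR\ge r_\delta$, it follows that $\Theta(x,r_l)\le\min\{\eta,2^{-l}\eta+2\delta\}$. The difference $m_i^{x,r_l}-m_i^{x,r_{l+1}}$ solves a linear uniformly elliptic equation in $B^n_{r_{l+1}}(x)$. Its value at $x$ is therefore bounded by a multiple of its mean absolute value, hence by $C(2^{-l}+\delta)$. At the last radius we have $|m_i^{x,r_l}-f_i|\le Cr_\delta$. Summing over the $O(\log R)$ radii gives
\[
 k_i(f_{i+1}-f_i)(x)\ge(2-C\delta)\log R-C_\delta,
\]
with $C$ independent of $\delta$. This proves \eqref{gap}.

Let $P$ be zeros over $RV$, and let $u(P+\cdot)\to U$. Choose $r\to\infty$ slowly, with $r=o(\log R)$. By \eqref{gap}, only one graph meets $B_{2r}(P)$. By Proposition~\ref{layers} and \eqref{decay}, every vertical line has bounded energy, and outside a base set of measure $o(r^n)$ its energy in $B_r(P)$ is at most $\sigma_0+o(1)$. Thus the energy ratio of $U$ at infinity is at most $\sigma_0\omega_n$. By Wang \cite[Theorem~11.1]{W17}, an entire solution with this bound and with $U(0)=0$ equals $g(e\cdot X)$. Lemma~\ref{flat} makes $e$ vertical, which proves the last assertion.
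\end{proof}

Over $RV$, the zero set therefore consists of the smooth graphs of the $f_i$, with $|Df_i|+|D^2f_i|\to0$. By \eqref{decay}, each level set $\{u=t\}$ with $|t|\le b$ also consists of $Q$ graphs. They lie at bounded distance from the zero graphs, and their slopes tend to zero.

\subsection{Second-order estimates}
By \eqref{Heq}, the mean curvature of the level sets is controlled by $\xi$. The following estimate is a weak form of those in \cite[Section~6]{WW}. We give a direct proof that allows $k_+\ne k_-$.

\begin{lemma}\label{point}
Fix $\delta\in(0,1/8)$, $\theta<1$ and $L>0$. Let $P$ lie on a zero graph $\Gamma$, and let $\rho\to\infty$. Suppose that $B_\rho(P)$ lies over $RV$ and that $|A_\Gamma|\le1/\rho$ in this ball. Then $\|\xi\|_{C^{1,\theta}(B_L(P))}\le C\rho^{-2+4\delta}$ for large $j$.
\end{lemma}

\begin{proof}
Let $t$ be the signed distance to $\Gamma$, with the sign of $u$ near $\Gamma$. Write $k=k_\pm$ for $\pm t>0$, and let $H$ be the mean curvature of $\Gamma$. Put
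\[
 \Omega=B_{\rho/2}(P)\cap\{k|t|<(2-\delta)\log\rho\},\qquad\phi=u-g(t).
\]
By Lemma~\ref{sep} and (K5), $\phi\to0$ uniformly in $\Omega$. Moreover, $\phi=0$ on $\Gamma$, and
\begin{equation}\label{lin}
 \Delta\phi-(W''(g(t))+o(1))\phi=-g'(t)\Delta t,\qquad|\Delta t|\le|H|+C|t|\rho^{-2},
\end{equation}
where $H$ is evaluated at the nearest point of $\Gamma$. Define
\[
 \varpi=\exp\bigl((1-\delta)k|t|+\rho^{-1/2}|X-P|\bigr),\qquad
 M=\max\Bigl\{\sup_\Omega|\phi|/\varpi,\ \sup_{\Gamma\cap\Omega}|H|/\varpi\Bigr\}.
\]
We claim that $M<\rho^{-2+4\delta}$. Otherwise choose a point $Y$ where one of the quotients is at least $M/2$, and put $\mu=M\varpi(Y)$. Then $\mu\to0$ and $\rho^{-2}=o(\mu)$. Since $\varpi(Y)\le\rho^{2-4\delta}$, we have $\dist(Y,\partial\Omega)\to\infty$. By \eqref{lin}, $\phi(Y+\cdot)/\mu$ is bounded in $W^{2,p}_{\rm loc}$ for every $p<\infty$. Let $\hat\phi$ be a limit.

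If $|t(Y)|\to\infty$, then $\Delta\hat\phi=k^2\hat\phi$ and $\hat\phi(0)\ne0$. After a reflection, $e^{-(1-\delta)kz}\hat\phi$ is bounded. This function solves a constant coefficient equation with negative zeroth-order term, so it vanishes, a contradiction.

Suppose that $t(Y)$ is bounded, and use $t$ as the last coordinate in the limit. On bounded sets about $Y$,
\begin{equation}\label{expand}
 \xi=g''(t)\phi-g'(t)Dt\cdot D\phi+O(\mu^2),\qquad|T|\le C(\rho^{-1}+|\phi|+|D\phi|+|D^2\phi|).
\end{equation}
Thus $|T|^2=o(\mu)$ in $L^p_{\rm loc}$. By \eqref{xieq}, $\xi/\mu$ is bounded in $W^{2,p}_{\rm loc}$ and converges in $C^1_{\rm loc}$ to
\[
 \hat\xi=g''\hat\phi-g'\partial_t\hat\phi,\qquad\text{where}\quad\Delta\hat\xi+2\kappa(t)\partial_t\hat\xi=0.
\]
By \eqref{lin}, $|\hat\phi|+|D\hat\phi|\le Ce^{(1-\delta)k|t|}$, and so $|\hat\xi|\le Ce^{-\delta k|t|}$. The strong maximum principle, applied to limits of horizontal translates, gives $\hat\xi=0$. Then $\hat\phi/g'$ is independent of $t$ and vanishes at $t=0$, so $\hat\phi=0$. By \eqref{Heq}, also $H/\mu\to0$. This contradicts the choice of $Y$ and proves the claim.

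The estimates \eqref{lin}, \eqref{expand} and \eqref{xieq}, now used about $P$ with $\mu=\rho^{-2+4\delta}$, prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(ii)}]
We first show that $\dist(x,\partial(RV))|D^2f_i(x)|$ is bounded on $RV$. If not, let $x$ be a maximum point and $\lambda=|D^2f_i(x)|$. Then $\lambda\to0$, and $|D^2f_i|\le2\lambda$ on a ball about $x$ of radius much larger than $1/\lambda$. Apply Lemma~\ref{point} with $\rho=1/(2\lambda)$, and rescale the graph by $\lambda$. By \eqref{Heq}, its mean curvature has $C^{1/2}$ norm at most $C\rho^{-1/2+4\delta}\to0$ on the unit ball. Its gradient tends to zero, and its Hessian is bounded. By Schauder estimates the Hessian tends to zero at the center, where it has norm one. This is a contradiction.

Over a smaller ball, we may thus apply Lemma~\ref{point} with $\rho=cR$. In the original variables, the mean curvatures of the level sets $\{u_j=t\}$, $|t|\le b$, have $C^\theta$ norm at most $CR^{-1+\theta+4\delta}$. This tends to zero if $4\delta<1-\theta$. The graphs tend to zero in $C^1$, and hence in $C^{2,\theta}$ by interior estimates for the mean curvature equation. A finite covering of $\overline B$ and (K1) complete the proof.
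\end{proof}

Curved limits are treated by the density argument from Federer's dimension reduction.

\begin{proof}[Proof of Corollary~\ref{curved}]
Let $\varrho_j(X)$ be the supremum of the $s\le1$ with the following property. The ball $B_s(X)$ lies in the domain, and in it the zero set coincides with a finite, possibly empty, disjoint union of graphs over an equatorial disk, each satisfying $\sup|Df|+s\sup|D^2f|+s^{1+\theta}[D^2f]_\theta\le1$. If there is no such $s$, set $\varrho_j(X)=0$. These functions are $1$-Lipschitz, so a subsequence converges locally uniformly to some $\varrho$. Set $\Sigma=M\cap\{\varrho=0\}$.

Suppose that $\mathcal H^d(\Sigma)>0$ for some $d>n-10$, $d\ge0$. By the density theorem for Hausdorff content, there are $X\in\Sigma$ and $\lambda_l\to0$ such that the sets $\lambda_l^{-1}(\Sigma-X)\cap\overline{B_{1/2}}$ have $\mathcal H^d_\infty$ content bounded below. A Hausdorff limit $\Sigma_\infty\subset T_XM$ then has $\mathcal H^d(\Sigma_\infty)>0$. Choose $j_l$ so large that $\varrho_{j_l}\le\lambda_l/l$ on $\Sigma\cap B_{\lambda_l}(X)$ and that $u_{j_l}(X+\lambda_l\,\cdot)$ satisfies \eqref{planar} with the hyperplane $T_XM$. By Theorem~\ref{main}(ii), $\Sigma_\infty$ lies in the singular set of this sequence. This contradicts Theorem~\ref{main}(i).
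\end{proof}

\section{A stable solution with a neck}\label{s5}

In this section we prove Theorem~\ref{neck} by constructing ordered barriers. The supersolution has two layers and is an exact solution outside a cylinder. The subsolution is a small displacement of it, cut off near that cylinder. The notation is independent of the previous sections.

All barriers are radial in $x$ and even in $z$. With $t=|x|^2/2n$, radial functions satisfy
\[
 \Delta_xh=h_t+\frac{2t}nh_{tt},\qquad|D_xh|^2=\frac{2t}nh_t^2.
\]
We choose a small $\mu>0$, then $t_0\ge1$, and finally a large $n$. \emph{The constants $c,C$ depend only on $W$.} The symbol $o(1)$ denotes a quantity that is small when $\mu$ is small and $n$ is large in terms of $\mu$ and $t_0$. We write $k=k_+$ and $\mathcal N(v)=\Delta v-W'(v)$. The norm and product of $L^2(\R_z)$ are $\|\cdot\|$ and $(\cdot,\cdot)$.

\subsection{The supersolution}
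Let $A>0$ be defined by $1-g(\tau)\sim Ae^{-k\tau}$ as $\tau\to\infty$. For large $f$, put $p_\pm=1-g(f\pm z)$ and $\beta=W'''(1)/k^2$, and define
\[
 G_f=1-p_+-p_--\beta p_+p_-,\qquad Z_f=g'(f+z)+g'(f-z),\qquad I(f)=\frac{2k^2A^2}{\sigma_0}e^{-2kf}.
\]
The error $E_f=\partial_z^2G_f-W'(G_f)$ is a smooth function of $(p_+,p_-)\in[0,2]^2$ that vanishes on both axes. The choice of $\beta$ removes its quadratic term. Hence $E_f$ and $\partial_fE_f$ are $O(p_+p_-(p_++p_-))$, and
\begin{equation}\label{profile}
 |E_f|+|\partial_fE_f|\le CI(f)e^{-k||z|-f|},\qquad|\partial_fG_f-Z_f|\le Cp_+p_-\le CI(f).
\end{equation}
For fixed $\tau=f-z$, the function $e^{2kf}E_f$ converges as $f\to\infty$ to $-y''+W''(g)y$, where $y=Ae^{k\tau}(1+\beta(1-g))$. The integral of this limit against $g'$ is $[g''y-g'y']_{-\infty}^{\infty}=-2k^2A^2$. Since $\|Z_f\|^2\to2\sigma_0$, we obtain, as $f\to\infty$,
\begin{equation}\label{proj}
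 (E_f+I(f)Z_f,Z_f)=o(I(f)),\qquad\|\partial_z^2Z_f-W''(G_f)Z_f\|+\|\partial_fG_f-Z_f\|\to0.
\end{equation}
The spectral gap of $-\partial_z^2+W''(g)$ above its kernel $\R g'$ gives, for even $\phi$ and large $f$,
\begin{equation}\label{coer}
 \|\phi_z\|^2+(W''(G_f)\phi,\phi)+(\phi,Z_f)^2\ge c(\|\phi\|^2+\|\phi_z\|^2).
\end{equation}

Define $f_0$ by $I(f_0)=\mu$, and set $a(t)=(\mu^{-1}+(t-t_0)_+)^{-1}$ and $K=1+\mu t_0$. Then $ta\le K$. For $\gamma>0$ and $t>t_0$,
\begin{equation}\label{super}
 \Delta a^\gamma=-\gamma a^{\gamma+1}\bigl(1-2(\gamma+1)ta/n\bigr).
\end{equation}
Thus $a^\gamma$ is superharmonic on $\R^n$ once $n\ge2(\gamma+1)K$.

\begin{lemma}\label{upper}
There is a function $\overline u=G_{f(x)}+\phi$ with $\mathcal N(\overline u)\le0$, where the inequality is strict for $t\le t_0$ and is an equality for $t\ge t_0+1$. Moreover, $f$ is nondecreasing in $t$, equals $f_0$ for $t\le t_0$, and
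\begin{equation}\label{fest}
 ca\le I(f)\le Ca,\qquad0\le\Delta f\le Ca,\qquad|Df|^2\le CKa/n,\qquad|\phi|\le Ca.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)$ increase continuously from $0$ to $1$ on $[t_0,t_0+1]$. For a continuous function $e(t)$ with $|e|\le1/2$, let $f$ be the radial solution of
\[
 \Delta f=\chi(1+e)I(f),\qquad f(0)=f_0.
\]
Then $f_t(t)=\frac n2t^{-n/2}\int_0^ts^{n/2-1}\Delta f(s)\,ds\ge0$. Since $I(f)$ is nonincreasing, for large $n$ we have $f_t\ge I(f)/4$ on $t\ge t_0+2$. Integrating $(1/I(f))_t=2kf_t/I(f)$ gives $I(f)\le Ca$. As $t^Ka$ is nondecreasing, the formula for $f_t$ yields $f_t\le Ca$. Hence $t^{CK}I(f)$ is nondecreasing, and the same formula yields $f_t\le CI(f)$ for large $n$. Integrating again, we get $I(f)\ge ca$. This proves the bounds for $f$, uniformly in $e$.

Write $G=G_{f(x)}$ and $Z=Z_{f(x)}$, and consider the linear problem
\[
 \mathcal L\phi:=\Delta\phi-W''(G)\phi-(\phi,Z)Z=h,\qquad\|h(x,\cdot)\|\le a.
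\]
For $h$ compactly supported in $x$, \eqref{coer} provides a solution in $H^1$. By \eqref{coer} and Kato's inequality, $\Delta_x\|\phi\|\ge c\|\phi\|-\|h\|$. Since $a$ is superharmonic, $\|\phi\|\le Ca$. An exhaustion gives a solution for general $h$, and it is unique among those with $\|\phi\|$ bounded. Now $\phi=\int_0^\infty e^{-s}e^{s\Delta}\tilde h\,ds$, where $\tilde h=\phi-\Delta\phi$ satisfies $\|\tilde h\|\le Ca$. For a horizontal unit vector $v$, the Gaussian kernel gives
\[
 \sup_z|e^{s\Delta}\tilde h|\le Cs^{-1/4}e^{s\Delta_x}\|\tilde h\|,\qquad
 \|\partial_ve^{s\Delta}\tilde h\|\le(2s)^{-1/2}\bigl(e^{s\Delta_x}\|\tilde h\|^2\bigr)^{1/2}.
\]
Both $a$ and $a^2$ are superharmonic. Therefore
\begin{equation}\label{linest}
 \|\phi\|+\sup_z|\phi|+\|\partial_v\phi\|\le Ca,
\end{equation}
with $C$ independent of $n$.

Let $N(\phi)=W'(G+\phi)-W'(G)-W''(G)\phi$. Since $\|N(\phi)\|\le C\|\phi\|\sup_z|\phi|$ and $a\le\mu$, the contraction principle gives a unique solution, satisfying \eqref{linest}, of
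\begin{equation}\label{nonlin}
 \mathcal L\phi=N(\phi)-(E_f+I(f)Z)-(\partial_fG-Z)\Delta f-\partial_f^2G\,|Df|^2.
\end{equation}
Its projection $\pi=(\phi,Z)$ satisfies
\[
 \Delta\pi-\|Z\|^2\pi=(\mathcal L\phi,Z)-(\phi,Z_{zz}-W''(G)Z)+2(Df\cdot D_x\phi,\partial_fZ)+(\phi,\Delta_xZ).
\]
By \eqref{proj}, \eqref{fest} and \eqref{linest}, the right side is $o(1)a$. The maximum principle gives $|\pi|\le o(1)a\le I(f)/2$.

Thus $e\mapsto-\pi/I(f)$ maps the convex set $\{|e|\le1/2\}$ into itself. For local uniform convergence, this map has relatively compact image by \eqref{linest}, and it is continuous by uniqueness. The Schauder--Tychonoff theorem provides a fixed point. For this $e$, \eqref{nonlin} gives
\[
 \mathcal N(G+\phi)=(\Delta f-I(f)+\pi)Z=-(1-\chi)(I(f)-\pi)Z.\qedhere
\]
\end{proof}

\subsection{The subsolution and the annihilation of the layers}
We now move the layers toward each other and lower the profile slightly, in the manner of Fife--McLeod \cite{FM}. By \eqref{super}, a large dimension permits a displacement that decays fast enough to dominate all errors.

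\begin{lemma}\label{lower}
There is a continuous weak subsolution $\underline u$, which is not a solution, such that $-1\le\underline u\le\overline u$ and $\sup_z(\overline u-\underline u)\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
On $t\ge t_0+1$, put $\tilde f=f-a^\gamma$ and $u_1=G_{\tilde f}+\phi-C_1a^{\gamma+1}$, where $C_1$ and $\gamma$ will depend only on $W$. We subtract the equation $\mathcal N(\overline u)=0$ from $\mathcal N(u_1)$. By \eqref{profile}, \eqref{super} and \eqref{fest},
\begin{gather*}
 \Delta_x(G_{\tilde f}-G_f)\ge a^{\gamma+1}\bigl(\tfrac\gamma2Z_{\tilde f}-C-o(1)\bigr),\qquad
 |E_{\tilde f}-E_f|\le Ca^{\gamma+1},\qquad\Delta a^{\gamma+1}\le0,\\
 |W'(G_{\tilde f}+\phi)-W'(G_{\tilde f})-W'(G_f+\phi)+W'(G_f)|\le Ca^{\gamma+1}.
\end{gather*}
Consequently,
\[
 \mathcal N(u_1)\ge a^{\gamma+1}\bigl(\tfrac\gamma2Z_{\tilde f}+C_1W''(G_{\tilde f})-C-o(1)\bigr).
\]
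At every point, $W''(G_{\tilde f})\ge c$ or $Z_{\tilde f}\ge c$. Choosing $C_1$ large, then $\gamma$ large, and then $\mu$ small, we obtain $\mathcal N(u_1)\ge a^{\gamma+1}$. Since $\partial_fG_f\ge-Ca$, we also have $u_1\le\overline u$.

Let $K_1=\max_{[-5,2]}|W''|$ and $\nu=3e^{-K_1(t-t_0-1)}$. For large $n$,
\[
 \mathcal N(u_1-\nu)\ge a^{\gamma+1}-\frac{2t}nK_1^2\nu>0\qquad\text{on }t\ge t_0+1.
\]
Moreover, $u_1-\nu<-1$ near $t=t_0+1$. We let $\underline u=\max\{u_1-\nu,-1\}$, extended by $-1$ for $t\le t_0+1$. It remains to check that $\overline u\ge-1$. Since $\overline u\ge-1-o(1)$, the function $(-1-\overline u)_+$ is a bounded subsolution of $\Delta-c$, and hence vanishes.
\end{proof}

We choose $t_0$ by means of the following standard fact about the parabolic equation.

\begin{lemma}\label{ann}
Let $v_s=v_{zz}-W'(v)$ on the line. Suppose that $v(0,\cdot)$ is smooth, takes values in $[-1,1]$, and equals $-1/2$ outside a bounded interval. Then $v(s,\cdot)\to-1$ uniformly as $s\to\infty$.
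\end{lemma}

\begin{proof}
By \cite[Theorem~3.1]{FM}, a solution with values in $[-1,1]$ whose initial datum has a negative limit at $-\infty$ and a positive limit at $+\infty$ converges uniformly to a translate of $g$. By comparison, $v(s,z)\le g(b-|z|)+o(1)$ as $s\to\infty$, for some $b$.

For small $\lambda>0$, the equation $B''=W'(B)-\lambda$ has an even solution $B<1$ that decreases in $|z|$ to a limit slightly above $-1$. As $\lambda\to0$, it tends locally uniformly to $1$. For small $\lambda$, we have $\inf(B-g(b-|z|))>0$. Indeed, this holds on any fixed bounded interval and at infinity. In between it follows from the maximum principle, because $W$ is convex near $-1$. Hence $v(s,\cdot)\le B$ for some $s$.

The solution starting from $B$ decreases in time to a stationary solution that is even, nonincreasing in $|z|$, less than $1$, and tends to $-1$ at infinity. The first integral at $z=0$ shows that this stationary solution is $-1$. Monotonicity in $|z|$ makes the convergence uniform.
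\end{proof}

\begin{proof}[Proof of Theorem~\ref{neck}]
Having fixed $\mu$, choose $v$ as in Lemma~\ref{ann} with $v(0,\cdot)\ge\min\{1,G_{f_0}+C\mu\}$, where $C$ is the constant in \eqref{fest}. Fix $t_0$ so that $v(t_0,\cdot)\le-1/2$, and then take $n$ large.

On a large ball, minimize the energy among functions between $\underline u$ and $\overline u$ with boundary values $\overline u$. The minimizer solves the equation, because the obstacles are a subsolution and a supersolution. By the strong maximum principle it touches neither obstacle in the interior, so it is stable. Letting the radius tend to infinity, we obtain a stable entire solution with $\underline u\le U\le\overline u$. By the maximum principle, $|U|\le1$.

As $|x|\to\infty$, we have $U-G_{f(x)}\to0$ uniformly in $z$, with $f\to\infty$, $f=O(\log|x|)$ and $Df\to0$. Over bounded sets of $x$, the zeros of $U$ are bounded because $U\le\overline u$. Interior estimates and (K5) therefore give $\int|DU|^2\,dz\to2\sigma_0$, with exponential decay away from $z=\pm f(x)$. This proves \eqref{planar} with $Q=2$.

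On the cylinder $\{t\le t_0\}$, put $V(x,z)=v(t_0-t,z)$. Then $U\le V$ on its boundary, and $\mathcal N(V)=2tv_{ss}/n$. Hence
\[
 (\Delta-q)(U-V)\ge-C'/n,\qquad|q|\le K_1,
\]
where $C'$ depends on $W,\mu,t_0$ but not on $n$. For large $n$, the positive function $e^{-4K_1t}$ satisfies $(\Delta-q)e^{-4K_1t}\le-K_1e^{-4K_1t}$ on this cylinder. The maximum principle for $e^{4K_1t}(U-V)$ yields $U-V\le C'e^{4K_1t_0}/(K_1n)$. Thus $U(0,z)\le-1/4$ for all $z$ when $n$ is large.
\end{proof}

\end{document}
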